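\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\M}{\mathbf M}
\newcommand{\U}{\mathbf U}
\newcommand{\F}{\mathbf F}
\newcommand{\K}{\mathbf K}
\newcommand{\G}{\mathbf G}
\newcommand{\E}{\mathbf E}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\Id}{\mathbf I}
\DeclareMathOperator{\per}{per}

\title{Coefficient-free low-rank approximation and a nearly linear direct solver for planar finite element problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper deals with the compression of discrete harmonic spaces and with direct solvers for two-dimensional elliptic problems with heterogeneous, high-contrast coefficients. We prove that in every totally nonnegative matrix, at least one of any two crossing blocks admits low-rank approximations that converge exponentially at a universal rate. It follows that the discrete Dirichlet-to-Neumann map of every planar network is close to a hierarchical matrix of nearly linear size, with no constant depending on the coefficient or the mesh. From this we obtain a randomized direct solver for finite element systems with $N$ unknowns on shape-regular meshes. Its set-up cost is $N$ times a polylogarithm of $N$, the contrast and the inverse tolerance, and each solve costs $N$ times a double logarithm of these quantities. Within the set-up cost it also yields the determinant, the diagonal of the inverse, and the boundary Schur complement of a subdomain. At high contrast and high accuracy, the best previous bounds for these tasks were the superlinear ones of exact nested dissection.
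\end{abstract}

\section{Introduction}\label{sec:1}
Elliptic problems with strongly heterogeneous coefficients arise whenever a material has structure on many scales. In subsurface flow or in fibre composites, the coefficient may change by many orders of magnitude from one mesh cell to the next, and the resulting large linear system often has to be solved for many right-hand sides. Many methods for reducing this cost exploit the same fact: seen from a distance, solutions of the homogeneous equation can be described by few parameters. This principle underlies multiscale finite elements \cite{HW}, the localized orthogonal decomposition \cite{MP}, and hierarchical matrices \cite{BH}.

It is most explicit in the multiscale spectral generalized finite element method (MS-GFEM) of Babu\v ska and Lipton \cite{BL,MSD}, whose local spaces attain the $n$-widths of spaces of $A$-harmonic functions. Ma and Scheichl \cite{MS} proved nearly exponential decay of these widths at the finite element level. They pointed out that forming a discrete harmonic space takes one local solve per boundary node, and they proposed the method as a non-iterative solver that can be reused for many right-hand sides. The decay rate was later improved by Ma \cite{Ma}. In the continuous setting the sharp exponent is now known: the bound of \cite{HMP} is $\exp(-c\sqrt{\alpha/\beta}\,n^{1/(d-1)})$, where $\beta/\alpha$ is the contrast; see also the references there. For prescribed subdomains a dependence on the contrast is unavoidable, because each well-conducting channel that enters the subdomain from outside contributes a width of order one.

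The same obstacle limits the theory of fast direct solvers. In two dimensions, exact nested dissection \cite{Geo,LRT} works for all coefficients. It needs $O(N^{3/2})$ operations, or $O(N^{\omega/2})$ with matrix multiplication of exponent $\omega>2$ \cite{AY}, and then $O(N\log N)$ per solve. Compressing its Schur complements gives nearly linear cost in practice \cite{XCGL,HY}, provided that certain blocks have low rank. Such rank bounds are known for constant coefficients \cite{CDGS}, for special high-contrast media \cite{Beb16}, and in general with constants that depend on the contrast \cite{BH,Beb07}. The guarantees for the sparse factorizations of \cite{SSO} also depend on the contrast. Graph Laplacian solvers \cite{ST,KM} are robust, but they spend at least $N\log(1/\varepsilon)$ operations on each solve with tolerance $\varepsilon$. The cost of the related approximate factorizations and determinants \cite{KS,DPPR} grows like a power of $1/\varepsilon$.

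In this paper we remove this obstacle in two dimensions. We show that the Schur complements of planar problems can always be compressed with exponential accuracy, if the blocks are chosen adaptively (Theorem~\ref{thm:blocks}). For M-matrices the rate is a universal constant. We then construct a direct solver whose cost is nearly linear in $N$ and polylogarithmic in both the contrast and $1/\varepsilon$ (Theorem~\ref{thm:main}). If these two quantities are polynomial in $N$, a solve costs $O(N\log\log N)$ operations. The solver applies to linear elements on any shape-regular triangulation with any scalar coefficient, and to every weighted planar graph Laplacian. To our knowledge, it is also the first nearly linear algorithm for the weighted number of spanning trees of a planar graph to inverse polynomial accuracy. The results are operation counts in exact arithmetic, and we have not optimized the polylogarithmic factors.

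The analysis uses neither a Caccioppoli inequality nor a Poincar\'e inequality. It rests on the total nonnegativity of planar response matrices \cite{CIM,Fom} and on the inequality
\[
2^{r^2}\det\K_{12}\det\K_{21}\le\per\K
\]
for totally nonnegative matrices $\K$ with $2\times2$ blocks of order $r$, which we have not found in the literature. Its proof uses the decomposition of pairs of path families into alternating curves, familiar from Temperley--Lieb immanants \cite{RS}. The part played by total nonnegativity is analogous to that of the Monge property in planar shortest path algorithms \cite{FR}.

Section~\ref{sec:2} formulates the problem, states the main theorem and recalls nested dissection. The crossing inequality is proved in Section~\ref{sec:3}. Section~\ref{sec:4} applies it to discrete harmonic spaces. The solver is constructed in Section~\ref{sec:5}, where we also return to the local eigenproblems of the MS-GFEM.

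\section{Problem formulation and nested dissection}\label{sec:2}
\subsection{Problem formulation}
Let $\Omega\subset\mathbb R^2$ be a bounded polygonal domain with a conforming, shape-regular triangulation, not necessarily quasi-uniform. We consider
\begin{equation}\label{eq:pde}
-\operatorname{div}(A\nabla u)=f\quad\text{in }\Omega,\qquad
\alpha|\xi|^2\le A(x)\xi\cdot\xi\le\beta|\xi|^2,
\end{equation}
where $A$ is symmetric and measurable. Dirichlet conditions are imposed on a nonempty union of boundary edges and Neumann conditions elsewhere. Let $\Lambda$ bound the ratio of the two eigenvalues of the mean of $A$ over each triangle. For a scalar coefficient $\Lambda=1$, whatever the contrast.

We work with the following algebraic description. Throughout, $\|\cdot\|$ is the spectral norm, $\|\cdot\|_\infty$ is the maximal absolute row sum, and $\preceq$ is the order of symmetric matrices. We call a matrix \emph{SDDM} if it is symmetric, positive definite and diagonally dominant, with nonpositive off-diagonal entries.

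\begin{assumption}\label{ass}
$\mathcal G$ is a plane graph on $V=\{1,\dots,N\}$, $N\ge3$. The symmetric matrices $\M$ and $\M_0$ have off-diagonal nonzeros only on edges of $\mathcal G$, and $\M_0$ is SDDM. For given $\lambda\ge1$ and $\kappa\ge2$,
\[
\lambda^{-1}\M_0\preceq\M\preceq\M_0\preceq\Id,\qquad \kappa^{-1}\Id\preceq\M,\qquad
\M_{ij}\le\lambda|(\M_0)_{ij}|\quad(i\ne j).
\]
\end{assumption}

After scaling, every SDDM matrix with a planar graph qualifies, with $\M_0=\M$ and $\lambda=1$. Finite element matrices qualify as well, even if they have positive off-diagonal entries.

\begin{lemma}\label{lem:fe}
After scaling, the stiffness matrix of linear finite elements for \eqref{eq:pde} satisfies Assumption~\ref{ass} with $\lambda\le C\Lambda$ and $\kappa\le CN^2\beta/\alpha$. Here $C$ depends only on the shape regularity.
\end{lemma}
\begin{proof}
Let $\beta_K$ be the larger eigenvalue of the mean of $A$ on the triangle $K$, and let $\mathbf L_K$ be the unweighted graph Laplacian of its three edges. The element matrix satisfies $c\Lambda^{-1}\beta_K\mathbf L_K\preceq\M_K\preceq C\beta_K\mathbf L_K$, so its entries are at most $2C\beta_K$ in modulus. Take $\M_0=C\sum_K\beta_K\mathbf L_K$, restricted to the free nodes. The valences are bounded, so $\|\M_0\|\le C\beta$. Every free node is joined to a Dirichlet node by at most $N$ edges, so $\M\succeq c\alpha N^{-2}\Id$.
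\end{proof}

We count arithmetic operations, comparisons, square roots and logarithms of real numbers. From now on $C$ denotes absolute constants.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold, let $0<\varepsilon\le1/2$, and set $\ell=\lambda\log(N\kappa/\varepsilon)$. There is a randomized algorithm whose output is always correct and which computes the following in an expected number of $N\ell^C$ operations.
\begin{enumerate}
\item[(i)] A linear operator $\G$ with $\|\G-\M^{-1}\|\le\varepsilon$. It is stored in $O(N\log\ell)$ numbers and is applied to a vector in $O(N\log\ell)$ operations. A single entry of $\G$ is evaluated in $\sqrt N\,\ell^C$ operations.
\item[(ii)] The number $\log\det\M$, with error at most $\varepsilon$.
\item[(iii)] All entries of $\M^{-1}$ on the diagonal and on the edges of $\mathcal G$, with error at most $\varepsilon$.
\end{enumerate}
Moreover, if the vertices of a set $T$ lie on one face of $\mathcal G$, then the Schur complement of $\M$ onto $T$ can be computed with error at most $\varepsilon$ in norm, in an expected number of $(N+|T|^2)\ell^C$ operations.
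\end{theorem}

Since $\M\preceq\Id$, part (i) bounds the relative error of every solve in the energy norm by $\varepsilon$.

\begin{rem}
Bilinear elements on shape-regular rectangles are covered too, if the eigenvalues of $A$ vary by a bounded factor within each element. Let $\mathbf m$ be an element matrix, with vertices in cyclic order. Put $t=16\max|\mathbf m_{ij}|$, $x=-\mathbf m_{13}/t$ and $y=-\mathbf m_{24}/t$, and let
\[
p_1=p_2=\tfrac14\bigl(1+\sqrt{1-8(x+y)}\bigr),\qquad p_3=x/p_1,\qquad p_4=y/p_1 .
\]
Then $\sum p_i=1$. With one auxiliary unknown $v$, the form $u^T\mathbf mu+t(v-\sum p_iu_i)^2$ has no couplings along the two diagonals. It is equivalent to $t$ times the Laplacian of a wheel graph, and eliminating $v$ returns $\mathbf m$.
\end{rem}

\subsection{Discrete harmonic spaces and nested dissection}
A \emph{piece} is a pair $(I,B)$ of disjoint vertex sets such that all neighbours of $I$ lie in $I\cup B$. A vector is discrete harmonic on the piece if $u_I=-\M_{II}^{-1}\M_{IB}u_B$. Its energy is given by the Schur complement $\M_{BB}-\U$, where
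\begin{equation}\label{eq:U}
\U=\M_{BI}\M_{II}^{-1}\M_{IB}.
\end{equation}
Under Assumption~\ref{ass} we have $0\preceq\U\preceq\Id$.

We say that the piece has $\eta$ \emph{holes} if the edges incident to $I$ are drawn without crossings on a sphere from which $\eta$ open disks with disjoint closures have been removed, and the vertices of $B$ lie on the $\eta$ circles. This splits $B$ into cyclically ordered sets $B^1,\dots,B^\eta$. An \emph{arc} is a possibly empty set of consecutive vertices of one $B^p$.

\begin{theorem}[\cite{KMS}]\label{thm:kms}
In $O(N\log N)$ operations one can compute a binary tree of height $L=O(\log N)$ whose nodes $t$ carry pieces $(I_t,B_t)$ with $O(1)$ holes, with the following properties. Let $\Gamma_t$ consist of the vertices of $I_t$ that belong to $I_{t'}$ for no child $t'$ of $t$, and let $f_t=|\Gamma_t\cup B_t|$.
\begin{enumerate}
\item[(a)] The root carries $(V,\emptyset)$, there are $O(N)$ nodes, and $f_t=O(1)$ at the leaves.
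\item[(b)] If $t_1,t_2$ are the children of $t$, then $I_{t_1}$ and $I_{t_2}$ are disjoint subsets of $I_t$, and $B_{t_1}\cup B_{t_2}\subset\Gamma_t\cup B_t$.
\item[(c)] For every $x\ge1$, at most $CN/x^2$ nodes have $f_t\ge x$.
\end{enumerate}
\end{theorem}

This is the decomposition tree of Klein, Mozes and Sommer for a triangulation of $\mathcal G$, with $I_t$ and $B_t$ the inner and boundary vertices of a region. They state (c) in the following form: for each $r$ the tree contains a division into $O(N/r)$ regions with $O(r)$ vertices and $O(\sqrt r)$ boundary vertices each. These regions have $O(N/r)$ ancestors. Their descendants still have $O(\sqrt r)$ boundary vertices, because a region of size $n$ is split along $O(\sqrt n)$ vertices and the sizes decrease geometrically. This gives (c). Summing (c) over dyadic $x$, we obtain for $Q\ge2$
\begin{equation}\label{eq:sums}
f_t\le C\sqrt N,\qquad\sum_tf_t^2\le CN\log N,\qquad\sum_t\min\{f_t^2,Qf_t\}\le CN\log Q .
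\end{equation}

We recall the formulas of block elimination on this tree. Let $\U_t$ be the matrix \eqref{eq:U} of node $t$. Let $\M^{(t)}$ be the restriction of $\M$ to $\Gamma_t\cup B_t$, with the $B_t\times B_t$ block set to zero. By planarity it has $O(f_t)$ nonzeros. Extending matrices by zero and writing $\Gamma=\Gamma_t$, $B=B_t$, we have
\begin{equation}\label{eq:front}
\F=\F_t:=\M^{(t)}-\sum_{t'\text{ child of }t}\U_{t'},\qquad
\U_t=\F_{B\Gamma}\F_{\Gamma\Gamma}^{-1}\F_{\Gamma B}-\F_{BB}.
\end{equation}
Here $\|\F\|\le C$. The block $\F_{\Gamma\Gamma}$ is a Schur complement of a principal submatrix of $\M$, so its spectrum lies in $[\kappa^{-1},1]$. The determinant of $\M$ is the product of the $\det\F_{\Gamma\Gamma}$ over all nodes.

The system $\M x=b$ is solved by an upward and a downward sweep through the tree:
\begin{equation}\label{eq:sweep}
y_\Gamma=\F_{\Gamma\Gamma}^{-1}b_\Gamma,\quad b_B\leftarrow b_B-\F_{B\Gamma}y_\Gamma;
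\qquad\quad x_\Gamma=y_\Gamma-\F_{\Gamma\Gamma}^{-1}\F_{\Gamma B}x_B .
\end{equation}
The entries of $\Z=\M^{-1}$ on $\Gamma\cup B$ follow from those for the parent node by the downward recursion \cite{ET}
\begin{equation}\label{eq:sel}
\Z_{\Gamma B}=-\F_{\Gamma\Gamma}^{-1}\F_{\Gamma B}\Z_{BB},\qquad
\Z_{\Gamma\Gamma}=\F_{\Gamma\Gamma}^{-1}(\Id-\F_{\Gamma B}\Z_{B\Gamma}).
\end{equation}
Dense elimination costs $f_t^3$ operations at node $t$. By \eqref{eq:sums}, it suffices to reduce this to nearly $f_t^2$.

\section{A crossing inequality for totally nonnegative matrices}\label{sec:3}
A matrix is \emph{totally nonnegative} (TN) if all its minors are nonnegative. We use two classical facts due to Whitney and Loewner; see \cite{FZ}. The nonsingular TN matrices are dense among the square TN matrices. Each of them is a product of positive diagonal matrices and matrices $\Id+t\,e_ie_{i\pm1}^T$ with $t\ge0$.

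\begin{lemma}\label{lem:per}
Let $\K=\left(\begin{smallmatrix}\K_{11}&\K_{12}\\ \K_{21}&\K_{22}\end{smallmatrix}\right)$ be TN, with blocks of size $r\times r$. Then its permanent satisfies
\[
\per\K\ge2^{r^2}\det\K_{12}\det\K_{21}.
\]
\end{lemma}
\begin{proof}
By continuity we may assume that $\K=\K^{(1)}\cdots\K^{(p)}$ with factors as above. Consider the graph with vertices $(s,i)$, $0\le s\le p$, $1\le i\le2r$, which has an edge of weight $\K^{(s)}_{ij}$ from $(s-1,i)$ to $(s,j)$ whenever this entry is nonzero. No two edges cross. The vertices with $s=0$ are called sources and those with $s=p$ sinks. The weight of a family of paths is the product of its edge weights, with multiplicities.

The permanent is the total weight of all families of $2r$ paths that join the sources bijectively to the sinks. By the Cauchy--Binet formula, $\det\K_{12}$ is the total weight of the vertex-disjoint families from the sources $1,\dots,r$ to the sinks $r+1,\dots,2r$. We call these families red. Likewise $\det\K_{21}$ is the total weight of the vertex-disjoint blue families, from the sources $r+1,\dots,2r$ to the sinks $1,\dots,r$.

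Fix a multiset $H$ of edges that is the union of a red and a blue family. We compare the number of ways in which $H$ occurs on the two sides of the inequality.

Each vertex is visited at most twice, and each source and sink exactly once. The vertices visited twice form maximal stretches. A stretch is a single vertex or a path of doubled edges, and it is entered by two distinct edges and left by two distinct edges. Let $m$ be the number of stretches. At each stretch the two entering edges can be matched to the two leaving edges in two ways. Hence $H$ is the union of $2^m$ different families counted by the permanent.

Now delete the doubled edges. At each stretch join the two entering edges to each other, and do the same with the two leaving edges. We call these $2m$ junctions \emph{turns}. The remaining edges form curves, which are either closed or end at sources and sinks. In any decomposition of $H$ into a red and a blue family, the colour changes along a curve exactly at the turns. The colours at the sources and sinks are prescribed. Thus $H$ has at most $2^c$ such decompositions, where $c$ is the number of closed curves.

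It remains to show that $c\le m-r^2$. Between two consecutive layers $H$ has $2r$ edges, counted with multiplicity. They do not cross, so we can rank them $1,\dots,2r$ in the order of their endpoints. Along a curve the rank changes only at the turns, and there it changes by $\pm1$.

Fix one decomposition, and direct red edges forward and blue edges backward. This orients each curve. The open curves start at the red sources and the blue sinks, so the ranks at their starting points are $1,\dots,r$, each taken twice. They end at the blue sources and the red sinks, with the ranks $r+1,\dots,2r$ each taken twice. The total increase in rank is $2r^2$, so the open curves contain at least $2r^2$ turns. Each closed curve contains at least two. Therefore $2m\ge2r^2+2c$. Multiplying $2^m\ge2^{r^2}2^c$ by the weight of $H$ and summing over $H$ completes the proof.
\end{proof}

For a matrix $\K$ with finitely many rows and at most countably many columns, let
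\[
a_r(\K)=\inf\{\|\K-\K'\|_\infty:\operatorname{rank}\K'<r\}.
\]
This number bounds the Kolmogorov $(r-1)$-width of $\K$ in the maximum norm. We write $\K[X,Y]$ for the submatrix with rows $X$ and columns $Y$.

\begin{theorem}[Crossing inequality]\label{thm:cross}
Let $\K$ be TN with $\|\K\|_\infty<\infty$. Let $X_1,X_2$ be finite sets of rows with $X_1$ preceding $X_2$, and let $Y_1,Y_2$ be sets of columns with $Y_1$ preceding $Y_2$. Then for all $r\ge1$,
\[
a_r(\K[X_1,Y_2])\;a_r(\K[X_2,Y_1])\le r^2\,2^{-r}\,\|\K\|_\infty^2 .
\]
\end{theorem}
\begin{proof}
We may assume $\|\K\|_\infty=1$. For a matrix $\mathbf B$ set $v_0(\mathbf B)=1$ and
\[
v_j(\mathbf B)=\max_{|P|=j}\ \sum_{|Q|=j}|\det\mathbf B[P,Q]|,
\]
with $v_j=0$ if there are fewer than $j$ rows.

Fix $P_1\subset X_1$ and $P_2\subset X_2$ of size $r$. Apply Lemma~\ref{lem:per} to $\K[P_1\cup P_2,Q_1\cup Q_2]$ and sum over all $Q_1\subset Y_1$ and $Q_2\subset Y_2$ of size $r$. The sum of the permanents is at most the product of the $2r$ row sums. Hence
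\[
v_r(\K[X_1,Y_2])\,v_r(\K[X_2,Y_1])\le2^{-r^2}.
\]

It now suffices to prove $a_r(\mathbf B)\le r\,v_r(\mathbf B)^{1/r}$. We use an averaging argument of volume sampling type \cite{DRVW}. The claim is trivial if $\mathbf B$ has rank less than $r$. Otherwise choose $j\le r$ with $v_j/v_{j-1}\le v_r^{1/r}$, and a set $P$ of $j-1$ rows that attains $v_{j-1}$. For a row $x\notin P$ and a column set $Q$ with $\det\mathbf B[P,Q]\ne0$, the residual
\[
\rho_Q=\mathbf B[x,\cdot]-\mathbf B[x,Q]\,\mathbf B[P,Q]^{-1}\mathbf B[P,\cdot]
\]
vanishes on $Q$. Its entry at $y\notin Q$ is $\pm\det\mathbf B[P\cup\{x\},Q\cup\{y\}]/\det\mathbf B[P,Q]$. Therefore
\[
\sum_Q|\det\mathbf B[P,Q]|\,\|\rho_Q\|_1\le j\,v_j ,
\]
and some $Q$ has $\|\rho_Q\|_1\le jv_j/v_{j-1}$. Every row of $\mathbf B$ is thus within $r\,v_r^{1/r}$, in $\ell^1$, of the span of the rows in $P$.
\end{proof}

Given $\K$ and $r$, we call a block \emph{light} if its number $a_r$ is at most $r2^{-r/2}\|\K\|_\infty$, and \emph{heavy} otherwise. Two blocks in the position of Theorem~\ref{thm:cross} cannot both be heavy.

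\begin{corollary}\label{cor:tn}
Let $b\ge2$ and $0<\varepsilon\le1/2$. Every TN matrix $\K$ of order $b$ is within $\varepsilon\|\K\|_\infty$, in the norm $\|\cdot\|_\infty$, of a matrix that is stored in $O(b\log b\,\log(b/\varepsilon))$ numbers and applied to a vector in as many operations.
\end{corollary}
\begin{proof}
Split the rows and the columns into $2^j$ intervals by repeated halving. Each antidiagonal of the resulting array of blocks contains at most one heavy block, so fewer than $2\cdot2^j$ blocks are heavy. Starting from $\K$, subdivide heavy blocks and replace light blocks by approximations of rank less than $r$. For $r\ge2$ the process stops at the latest when the blocks have at most one entry. Each of the $O(\log b)$ levels contributes $O(2^j)$ blocks and $O(rb)$ numbers. There are $O(b)$ blocks in total, so the error is at most $Cbr2^{-r/2}\|\K\|_\infty$. Take $r=\lceil C\log(b/\varepsilon)\rceil$.
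\end{proof}

\section{Convergence analysis}\label{sec:4}
We now show that all but a linear number of the blocks of $\U$ have exponentially small widths. We begin with M-matrices, for which the bound is universal, and then pass to the general case.

\subsection{Exponential decay for M-matrices}
In this subsection $\M$ need not be symmetric. We assume that its off-diagonal entries are nonpositive, and that $\M_{II}=\mathbf D-\mathbf W$ has a positive diagonal part $\mathbf D$ and a convergent series $\sum_j(\mathbf D^{-1}\mathbf W)^j$. This holds, in particular, if $\M$ is symmetric positive definite with nonpositive off-diagonal entries. The principal minors of $\M_{II}$ are then positive. Moreover, $\U_{xy}$ is the sum of the nonnegative weights
\begin{equation}\label{eq:walk}
\frac{|\M_{xv_1}|\,|\M_{v_1v_2}|\cdots|\M_{v_ny}|}{\M_{v_1v_1}\cdots\M_{v_nv_n}}
\end{equation}
over all walks $x,v_1,\dots,v_n,y$ with $n\ge1$ and $v_i\in I$. The following lemma is known; we include its short proof.

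\begin{lemma}[\cite{CIM,Fom}]\label{lem:tn}
Let $x_1,\dots,x_r,y_r,\dots,y_1$ be distinct vertices that lie on one hole in this cyclic order. Then $\det(\U_{x_ay_b})_{a,b}\ge0$.
\end{lemma}
\begin{proof}
With $X=(x_a)$ and $Y=(y_b)$,
\[
\det\begin{pmatrix}0&\M_{XI}\\ \M_{IY}&\M_{II}\end{pmatrix}=(-1)^r\det\M_{II}\,\det\U[X,Y].
\]
Expand the left-hand side over permutations. The cycles through the first $r$ indices split into a family $\gamma$ of vertex-disjoint paths from $x_a$ through $I$ to $y_{\pi(a)}$. Each such cycle contributes minus the product of the moduli of its entries, and there are as many of them as $\pi$ has cycles. Hence
\[
\det\M_{II}\,\det\U[X,Y]=\sum_\gamma\operatorname{sgn}(\pi)\prod_{(i,j)\in\gamma}|\M_{ij}|\;\det\M[I\setminus\gamma,I\setminus\gamma].
\]
Disjoint paths in a disk do not cross, so $\pi$ is the identity and all terms are nonnegative.
\end{proof}

\begin{theorem}\label{thm:blocks}
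Let $\K$ be the product of any positive diagonal matrix with $\U$. Divide $B^p$ and $B^q$ into $s$ arcs each, using the same division if $p=q$. Then for every $r\ge1$, all but at most $5s$ of the $s^2$ blocks $\K[X,Y]$ satisfy
\[
a_{2r}(\K[X,Y])\le2r\,2^{-r/2}\,\|\K\|_\infty .
\]
\end{theorem}
\begin{proof}
We may assume $\K\ne0$. First let $p=q$, and regard a pair of different arcs as a chord of a polygon with $s$ corners. Suppose that the chords $(X,Y)$ and $(X',Y')$ cross. After exchanging them if necessary, the cyclic order is $X,X',Y,Y'$. By Lemma~\ref{lem:tn}, the matrix with rows $X\cup X'$ and with columns $Y\cup Y'$ in reverse order is TN. Its off-diagonal blocks are $\K[X,Y]$ and $\K[X',Y']$, so one of them is light. A noncrossing family has at most $2s$ chords. Counting both directions and the $s$ diagonal blocks, at most $5s$ blocks are heavy.

Now let $p\ne q$. Fill in the other holes and discard their vertices. The graph then lies in an annulus, and we lift it to the universal cover. This is a strip with the lifts of $B^p$ and $B^q$ on its two sides, both ordered from left to right. Define $\widetilde\K$ by the sums \eqref{eq:walk} over walks in the cover from the first side to the second, with the same row scaling as in $\K$. A walk lifts uniquely once its starting point is chosen, so
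\begin{equation}\label{eq:fold}
\K_{xy}=\sum_{\tilde y\text{ lift of }y}\widetilde\K_{\tilde x\tilde y}\qquad\text{for every lift $\tilde x$ of $x$}.
\end{equation}
In particular $\|\widetilde\K\|_\infty\le\|\K\|_\infty$. Every finite part of the lifted graph lies in a disk, and its walk sums converge. Lemma~\ref{lem:tn} and monotone convergence show that $\widetilde\K$ is TN. We keep the threshold $r2^{-r/2}\|\K\|_\infty$ for light blocks of $\widetilde\K$.

Denote the lifted arcs by $X_a$ and $Y_b$, $a,b\in\mathbb Z$, so that the deck transformation increases both indices by $s$. Let $f(a)$ be the largest $b$ for which $\widetilde\K[X_a,\bigcup_{b'\ge b}Y_{b'}]$ is heavy, and let $f(a)=-\infty$ if there is none. Since the row sums converge, $f(a)<\infty$, and clearly $f(a+s)=f(a)+s$. If $f\equiv-\infty$, then by \eqref{eq:fold} every block of $\K$ is a limit of light matrices, and is therefore light.

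Otherwise $g(a)=\max_{a'<a}f(a')$ is finite and nondecreasing, and $g(a+s)=g(a)+s$. For some $a'<a$ the block with rows $X_{a'}$ and columns $\bigcup_{b\ge g(a)}Y_b$ is heavy. By Theorem~\ref{thm:cross}, the block with rows $X_a$ and columns $\bigcup_{b<g(a)}Y_b$ is light. The block with rows $X_a$ and columns $\bigcup_{b>g(a+1)}Y_b$ is light because $f(a)\le g(a+1)$.

Selecting and adding up columns as in \eqref{eq:fold} increases neither ranks nor row sums. Thus $\K[X_a,Y_b]$ is a sum of two light matrices, unless $b$ is congruent modulo $s$ to an integer in $[g(a),g(a+1)]$. The number of such exceptions is at most
\[
\sum_{a=1}^s\bigl(g(a+1)-g(a)+1\bigr)=2s. \qedhere
\]
\end{proof}

\begin{rem}
If $\M$ is row diagonally dominant and we divide each row of $\U$ by the corresponding diagonal entry of $\M$, then $\K$ is a matrix of hitting probabilities and $\|\K\|_\infty\le1$. The proof of Corollary~\ref{cor:tn} then represents $\K$ with error $\varepsilon$ by $O(\eta^2b\log b\log(b/\varepsilon))$ numbers, where $b=|B|$. No constant depends on the contrast, the mesh, or the strength of a convection term. The position of the exceptional blocks does depend on the coefficient. For example, insulated parallel channels between two distant arcs make their block a multiple of a permutation matrix.
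\end{rem}

\subsection{General finite element matrices}
We return to Assumption~\ref{ass}. Positive off-diagonal entries destroy total nonnegativity. However, $\U$ can be recovered by extrapolation from a few M-matrices. We write $\sigma_j$ for the $j$-th largest singular value.

\begin{theorem}\label{thm:general}
Let $0<\delta\le1/2$ and $k=\lambda\log(N\kappa/\delta)$. There are explicit integers $m,R\le k^C$ such that, for every piece and every division into arcs as in Theorem~\ref{thm:blocks}, all but at most $5ms$ blocks satisfy $\sigma_R(\U[X,Y])\le\delta$.
\end{theorem}
\begin{proof}
Let $\M(z)=\M_0-z(\M_0-\M)$, and let $\U(z)$ be the corresponding matrix \eqref{eq:U}. For $0\le z\le1/(4\lambda)$, the matrix $\M(z)$ is positive definite with nonpositive off-diagonal entries. Hence Theorem~\ref{thm:blocks} applies to $\U(z)$, and $\|\U(z)\|_\infty\le\sqrt N$.

Set $\rho=1+1/(2\lambda)$. With $\mathbf S=(\M_0)_{II}^{1/2}$ we have $\M_{II}(z)=\mathbf S(\Id-z\E)\mathbf S$, where $0\preceq\E\preceq(1-1/\lambda)\Id$. For complex $|z|\le\rho$ this gives $\|\M_{II}(z)^{-1}\|\le2\lambda\kappa$, and in the same way $\|\M(z)\|\le2$. So $\U(z)$ is analytic on this disk, and $\|\U(z)\|\le8\lambda\kappa$.

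Interpolate $\U(z)$ at the points $z_j=j/(4\lambda m)$, $0\le j<m$, and evaluate at $z=1$. The Lagrange weights $w_j$ satisfy $|w_j|\le(4\lambda m)^m$. Hermite's formula gives
\[
\U-\sum_jw_j\U(z_j)=\frac1{2\pi i}\oint_{|z|=\rho}\ \prod_j\frac{1-z_j}{z-z_j}\;\frac{\U(z)}{z-1}\,dz .
\]
Each factor in the product has modulus at most $1/\rho$, so the norm of the integral term is at most $24\lambda^2\kappa\rho^{-m}$.

Choose the least $m$ for which this is at most $\delta/2$. Then choose the least $r$ with $m(4\lambda m)^m\,2r2^{-r/2}N\le\delta/2$. Both numbers are at most $k^C$. Consider a block that is exceptional for none of the $m$ matrices $\U(z_j)$. Since $\|\cdot\|\le\sqrt N\|\cdot\|_\infty$, the corresponding block of $\U$ is within $\delta$ of a matrix of rank less than $R=2rm$.
\end{proof}

\section{Direct solver based on adaptive compression}\label{sec:5}
The solver follows \eqref{eq:front} from the leaves to the root. Each $\U_t$ is first formed as a dense matrix and then compressed. The compressed form makes it cheap to apply the parent's matrix $\F$, and this in turn makes it cheap to form the parent's $\U$. In the next two lemmas $k=\lambda\log(N\kappa/\delta)$.

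\subsection{Compression and elimination}
\begin{lemma}\label{lem:compress}
Consider a piece with $O(1)$ holes and $b=|B|$. Let $0<\delta\le1/2$, and let a dense matrix $\widehat\U$ with $\|\widehat\U-\U\|\le\delta$ be given. In $b^2k^C$ operations one can compute a symmetric $\widetilde\U$ with $\|\widetilde\U-\U\|\le5N\delta$. It is stored in $bk^C$ numbers and applied in $bk^C$ operations.
\end{lemma}
\begin{proof}
Take $m$ and $R$ from Theorem~\ref{thm:general}, and put $R'=R\lceil\log_2(1/\delta)\rceil$. For each pair of holes, start with the block $\widehat\U[B^p,B^q]$. On a given block, perform up to $R'$ steps of Gram--Schmidt with column pivoting. If all residual columns have norm at most $4\delta$, accept the resulting low-rank approximation. Otherwise halve both arcs and treat the four sub-blocks in the same way. Blocks with at most one entry are always accepted.

We claim that a block with $\sigma_R(\U[X,Y])\le\delta$ is accepted; the argument is the usual one for greedy algorithms \cite{DPW}. The corresponding block of $\widehat\U$ has $\sigma_1\le2$ and $\sigma_R\le2\delta$. If the process does not end with a zero residual, the pivot norms satisfy $\rho_1\ge\dots\ge\rho_{R'}$. Their product is the volume spanned by $R'$ columns, so
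\[
\rho_{R'}^{R'}\le\sigma_1\cdots\sigma_{R'}\le2^{R'}\delta^{R'-R}\le(4\delta)^{R'} .
\]
The residual columns have norm at most $\rho_{R'}$, and the claim follows.

By Theorem~\ref{thm:general}, $O(m2^j)$ blocks are examined after $j$ halvings, and they have $O(b/2^j)$ rows and columns. The total work is $O(mR'b^2)$ and the storage is $O(mR'b\log(2b))$. Each entry of $\widehat\U$ changes by at most $4\delta$, which gives the error bound. Finally, replace the result by its symmetric part.
\end{proof}

To invert $\F_{\Gamma\Gamma}$ we need a preconditioner, for which constant accuracy is enough.

\begin{theorem}[\cite{SS,KS}]\label{thm:prec}
Let $\F'$ be an SDDM matrix of order $n$ and condition number at most $\kappa'$. In $n^2\log^C(3n\kappa')$ operations, a randomized algorithm returns a symmetric positive definite matrix $\PP'$ in implicit form, together with $\det\PP'$. The inverse of $\PP'$ is stored and applied at cost $n\log^C(3n\kappa')$. With probability bounded below by an absolute constant, $\frac12\F'\preceq\PP'\preceq2\F'$.
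\end{theorem}

To obtain this form of the cited results, add a ground vertex so that $\F'$ becomes a graph Laplacian, and drop the edges of weight below $\|\F'\|/(10n^2\kappa')$. Sparsify to $O(n\log n)$ edges by \cite{SS}, and compute the sparse approximate Cholesky factorization of \cite{KS}. The determinant of its grounded version is the product of the nonzero pivots, since all cofactors of a symmetric matrix with zero row sums agree. If a run exceeds its budget or gives a singular grounded matrix, return the identity.

\begin{lemma}\label{lem:invert}
Let $\F$ and $\F^0$ be the blocks $\F_{\Gamma\Gamma}$ of one node for $\M$ and for $\M_0$, of order $n$. Let $\widetilde\F$ and $\widetilde\F^0$ be symmetric approximations with errors at most $\delta\le1/(4N\kappa)$, each of which can be applied in $q\ge n$ operations. In an expected number of $nqk^C$ operations one can compute a linear operator $\mathbf Y$ and a number $\zeta$ with
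\[
\|\mathbf Y-\F^{-1}\|\le C\kappa^2\delta,\qquad|\zeta-\log\det\F|\le CN\kappa\delta .
\]
The operator $\mathbf Y$ is applied in $qk^C$ operations, using $\widetilde\F$ and $nk^C$ further stored numbers.
\end{lemma}
\begin{proof}
Being diagonally dominant with nonpositive off-diagonal entries is inherited by principal submatrices and Schur complements, so $\F^0$ is SDDM. Monotonicity of Schur complements gives $\lambda^{-1}\F^0\preceq\F\preceq\F^0$.

Form $\widetilde\F^0$ as a dense matrix, set its positive off-diagonal entries to zero, and add $N\delta$ to the diagonal. The result $\F'$ is diagonally dominant and $\|\F'-\F^0\|\le2N\delta$. Hence $\F'$ is SDDM and $\frac12\F^0\preceq\F'\preceq2\F^0$. Apply Theorem~\ref{thm:prec} and put $\PP=8\PP'$. In case of success,
\[
\widetilde\F\preceq\PP\preceq64\lambda\widetilde\F .
\]
Then $\E=\Id-\PP^{-1}\widetilde\F$ is self-adjoint in the $\widetilde\F$ inner product, with spectrum in $[0,1-1/(64\lambda)]$. So the Frobenius norm of $\E^J$ is at most $\delta$ for $J=\lceil Ck\rceil$.

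Compute $\E,\E^2,\dots,\E^J$ by applying $\E$ repeatedly to the $n$ unit vectors, and test this bound. If the test fails, draw a new $\PP'$. The expected number of trials is $O(1)$. Once the test is passed, set
\[
\mathbf Y=\sum_{j=0}^{J-1}\E^j\PP^{-1},\qquad\zeta=\log\det\PP-\sum_{j=1}^J\frac{\operatorname{tr}\E^j}{j}.
\]
We have $\mathbf Y\widetilde\F=\Id-\E^J$ and $\|\widetilde\F^{-1}\|\le2\kappa$, which gives the first estimate. Every eigenvalue $\mu$ of $\E$ satisfies $|\mu|\le\delta^{1/J}$, and therefore
\[
\sum_{j>J}\frac{|\mu|^j}{j}\le\frac{\delta}{J(\delta^{-1/J}-1)}\le\delta .
\]
Thus $|\zeta-\log\det\widetilde\F|\le n\delta$. Together with $|\log\det\widetilde\F-\log\det\F|\le2n\kappa\delta$, this gives the second estimate.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We treat $\M$ and $\M_0$ simultaneously; note that the pair $(\M_0,\M_0)$ also satisfies Assumption~\ref{ass}. With absolute constants $C_0$ and then $C_1$ chosen large enough, set
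\[
\delta_0=\varepsilon(N\kappa)^{-C_1(L+1)},\qquad\delta_j=(N\kappa)^{C_0j}\delta_0\quad(j\le L+1).
\]
Then $\log(1/\delta_0)\le C\ell^2$, so every factor $k^C$ below is at most $\ell^C$.

\emph{Set-up.} We show by induction that for a node $t$ of height $j$ we obtain a compressed $\widetilde\U_t$ with error at most $\delta_{j+1}$. Insert the children's compressed matrices into the first formula of \eqref{eq:front}. The resulting $\widetilde\F_t$ has error at most $2\delta_j$ and is applied in $f_t\ell^C$ operations. Lemma~\ref{lem:invert} provides $\mathbf Y_t$ and $\zeta_t$. Applying
\[
\widehat\U_t=\widetilde\F_{B\Gamma}\mathbf Y_t\widetilde\F_{\Gamma B}-\widetilde\F_{BB}
\]
to the unit vectors gives a dense approximation of $\U_t$ with error at most $C\kappa^2\delta_j$. Lemma~\ref{lem:compress} turns it into $\widetilde\U_t$, with error at most $CN\kappa^2\delta_j\le\delta_{j+1}$. The expected cost at $t$ is $f_t^2\ell^C$. By \eqref{eq:sums}, the total is $N\ell^C$.

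\emph{Part (i).} Define $\G$ by the sweeps \eqref{eq:sweep}, with $\F_{\Gamma\Gamma}^{-1}$ and $\F$ replaced by $\mathbf Y_t$ and $\widetilde\F_t$. Group the nodes by height. The exact sweeps are then a composition of $2(L+1)$ linear maps of norm at most $(N\kappa)^C$. Each of these is perturbed by at most $(N\kappa)^C\delta_{L+1}$. Hence $\|\G-\M^{-1}\|\le\varepsilon$ if $C_1$ is large.

At each node we keep the cheaper of the dense and the compressed representation. This costs $O(\min\{f_t^2,f_t\ell^C\})$ in storage and in work per solve, and \eqref{eq:sums} bounds the sum by $O(N\log\ell)$. For a unit right-hand side, the upward sweep is nonzero only along one path to the root. One component of the downward sweep also involves only one such path. So a single entry costs $CL\sqrt N\ell^C$ operations.

\emph{Parts (ii) and (iii).} The sum of the $\zeta_t$ approximates $\log\det\M$ with error at most $CN^2\kappa\delta_{L+1}\le\varepsilon$. Next, evaluate \eqref{eq:sel} with $\mathbf Y_t$ and $\widetilde\F_t$. Each product there applies a fast operator to at most $f_t$ vectors, so the cost at $t$ is $f_t^2\ell^C$. The errors grow by at most a factor $(N\kappa)^C$ per level, and so remain below $\varepsilon$. Every vertex and every edge of $\mathcal G$ is contained in some $\Gamma_t\cup B_t$.

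\emph{Schur complements.} Before computing the tree, place an auxiliary vertex in the given face and join it to $T$. This vertex carries no matrix entries and is afterwards deleted from all sets. Replace each piece by
\[
\bigl(I_t\setminus T,\ B_t\cup(I_t\cap T)\bigr).
\]
This needs one more hole, namely a small disk around the auxiliary vertex, to which the vertices of $I_t\cap T$ are moved along the auxiliary edges. Property (b) and the formulas \eqref{eq:front} remain valid, and $f_t$ grows by at most $|I_t\cap T|$. The sets $I_t$ of a given height are disjoint, so $\sum_t|I_t\cap T|^2\le(L+1)|T|^2$. The set-up therefore costs $(N+|T|^2)\ell^C$, and $\M_{TT}-\widehat\U_{\rm root}$ is the desired approximation. \qed

\subsection{The local eigenproblems of the MS-GFEM}
Let $\omega^*$ be a simply connected union of triangles with $n$ nodes, and let $T\neq\emptyset$ be the set of free nodes on the closure of $\partial\omega^*\cap\Omega$. Let $\chi$ be a partition of unity function supported in $\overline\omega$, $\omega\subset\omega^*$, with $0\le\chi\le1$ and $|\nabla\chi|\le C/\operatorname{diam}\omega$. Denote by $\mathbf A$ and $\mathbf C$ the matrices of the forms
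\[
\int_{\omega^*}A\nabla u\cdot\nabla v\qquad\text{and}\qquad\int_\omega A\nabla(\chi u)\cdot\nabla(\chi v),
\]
and by $\mathbf H$ the discrete harmonic extension from $T$. The local eigenproblem of \cite{MS} is the pencil $(\mathbf H^T\mathbf A\mathbf H,\ \mathbf H^T\mathbf C\mathbf H)$. The next result forms it without solving one local problem for each node of $T$.

\begin{corollary}
For fixed $\Lambda$ and shape regularity, both matrices of the pencil can be computed with error at most $\varepsilon\beta$ in norm, in an expected number of $O\bigl((n+|T|^2)\log^C(n\beta/(\alpha\varepsilon))\bigr)$ operations.
\end{corollary}
\begin{proof}
Normalize $\beta=1$. The positive semidefinite matrix $\mathbf C$ has bounded norm and is supported on the diagonal and the mesh edges. Let $\Id_T$ be the diagonal projection onto $T$, and set $\kappa=C'n^2/\alpha$, where $C'$ and $c$ below depend on $\Lambda$ and the shape regularity. As in Lemma~\ref{lem:fe}, the matrices $\mathbf A+\Id_T+\tau\mathbf C$ satisfy Assumption~\ref{ass} after scaling, uniformly for $0\le\tau\le c/\kappa$. The set $T$ lies on the outer face. The Schur complements onto $T$ satisfy
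\[
\mathbf S(0)=\mathbf H^T\mathbf A\mathbf H+\Id,\qquad
\mathbf S(\tau)=\mathbf S(0)+\tau\mathbf H^T\mathbf C\mathbf H+O(\tau^2\kappa^3),
\]
since $\|\mathbf H\|=O(\kappa)$. Take $\tau=c\varepsilon\kappa^{-3}$, compute $\mathbf S(0)$ and $\mathbf S(\tau)$ with error $\tau\varepsilon/4$ by Theorem~\ref{thm:main}, and form the difference quotient.
\end{proof}

\section{Conclusions}
We have shown that the Dirichlet-to-Neumann maps of planar discrete elliptic problems can be compressed with exponential accuracy for arbitrary coefficients. The reason is a crossing inequality that holds for all totally nonnegative matrices. The coefficient decides which blocks have low rank, but it does not affect the bound on the number of the remaining blocks. Combined with nested dissection, this gives a direct solver of nearly linear cost, in which the contrast enters only through its logarithm.

The argument depends on planarity and does not extend to three dimensions, where conducting channels can pass one another. The solver also has polylogarithmic factors that are too large for the present bounds to predict running times, and we have not analysed rounding errors. The blocks are found from the matrix entries alone, by a test that is easy to add to existing rank-structured multifrontal codes. It would be interesting to study such an implementation on high-contrast media.

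\end{document}
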